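# Naked singularities with a slowly varying self-similarity parameter for the spherically symmetric Einstein-scalar field system

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the past light cone of Christodoulou's $k$-self-similar naked singularity, $r\,d\phi/dr$ equals a constant $k$ with $0<k^2<1/3$. Singh showed that this constant can be perturbed by a small function that vanishes to high order at the singularity. We show that the perturbation need neither vanish nor be small. Every sufficiently slowly varying function of $\log r$, with values in a given compact subinterval of $(0,1/\sqrt3)$, is realized by a naked singularity arising from asymptotically flat $C^{1,\beta}$ data. The interior is locally unique. The solution inherits any rate of convergence of the cone data, up to the Cauchy horizon. As an application we obtain naked singularities that are not asymptotically self-similar: their blow-up limits form a whole interval of Christodoulou's solutions. The main step is a Liouville theorem for the linearized backwards problem, valid for all $0<k^2<1$.

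## 1 Introduction

We study spherically symmetric solutions of
$$\mathrm{Ric}[g]=2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0. \tag{1.1}$$
Christodoulou constructed naked singularities for this system [4], and proved that they are non-generic among solutions of bounded variation [5]. His examples are self-similar near the singular point $\mathcal O$. Along the past light cone $\mathcal N$ of $\mathcal O$ they satisfy $r\,d\phi/dr=k$, up to the sign of $\phi$, where $0<k^2<1/3$.

Singh [13] asked which other data on $\mathcal N$ bound a naked singularity. He proved that one may add a small perturbation of order $r^\alpha$, provided $\alpha$ is large. His solutions converge to the background at rate $\alpha$ in the interior and at a small rate in the exterior. Uniqueness of the interior was left open.

Our main result, stated precisely in Section 3, is the following.

**Theorem (rough version).** *Let $J\subset(0,1/\sqrt3)$ be a compact interval. There is $\epsilon>0$ such that every $C^1$ function $K:\mathbb R\to J$ with $|K'|\le\epsilon$ occurs as*
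$$r\frac{d\phi}{dr}\Big|_{\mathcal N}=K(\log r)$$
*for a naked singularity arising from asymptotically flat $C^{1,\beta}$ data with a regular center.*

For Christodoulou's backgrounds, and throughout the range $0<k^2<1/3$, this improves [13] in four ways.

1. No decay is required. Every $\alpha\ge0$ is allowed.
2. The data need not stay near one self-similar solution. The function $K$ may cross $J$ infinitely often.
3. The interior is unique in a scale-invariant neighborhood.
4. The solution converges at the same rate as the data, in the interior and in the exterior.

In particular, the blow-up limit of a naked singularity need not be unique, even up to symmetries. The mass ratio $2m/r$ along $\mathcal N$ can oscillate forever across any compact subinterval of $(0,1/4)$.

### 1.1 Related works

Singh [14] studied linear waves on $k$-self-similar interiors for $k^2\ll1$. Singh and Zheng [15] and Zheng [16] proved forward stability for $k^2\ll1$ in a localized Hölder topology. Li [9] proved instability below the regularity of the background.

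Zheng [17] constructed charged naked singularities whose interiors are perturbations of self-similar solutions. Cicortas and Kehle [6] constructed discretely self-similar exteriors, without an interior. Reiterer and Trubowitz [10] gave a computer-assisted construction of Choptuik's discretely self-similar solution. Vacuum naked singularities were constructed in [11, 12]. We know of no earlier naked singularity for (1.1) that is asymptotic to neither a continuously nor a discretely self-similar solution.

Several tools below are borrowed. The backwards formulation is from [13], and the reduction to equations along null cones goes back to [2]. The division of the exterior into regions follows [11, 13]. Gauge-invariant perturbation theory was developed in [8], and was applied to the Roberts solution in [7]. The scaling field is used as a multiplier in [14]. Our monotone energy is analogous to that of Antonini and Merle [1].

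### 1.2 Guide to the paper

Section 2 gives the equations and Section 3 states the results. Sections 4 and 5 construct the interior and the exterior. Appendix A derives the properties of the self-similar solutions that we use.

## 2 Preliminaries

### 2.1 Formulations of the system

Write $g=-\Omega^2du\,dv+r^2g_{S^2}$, and set
$$\mu=\frac{2m}{r}=1+\frac{4r_ur_v}{\Omega^2},\qquad x=\frac{\mu}{1-\mu},\qquad L=\frac r{r_v}\partial_v,\qquad \underline L=\frac r{r_u}\partial_u,$$
$$\theta=L\phi,\qquad \zeta=\underline L\phi .$$
Where $r_ur_v\neq0$, the Hawking mass formulation of (1.1) (see [13, Section 2.2]) reads
$$r_{uv}=x\,r_ur_v/r, \tag{2.1}$$
$$L\zeta=-x\zeta-\theta,\qquad \underline L\theta=-x\theta-\zeta, \tag{2.2}$$
$$Lx=(1+x)(\theta^2-x),\qquad \underline Lx=(1+x)(\zeta^2-x). \tag{2.3}$$
A solution determines $\Omega$, and determines $\phi$ up to a constant. The system is invariant under relabeling the null cones, under $r\mapsto\lambda r$, and under the *exchange* $(L,\theta)\leftrightarrow(\underline L,\zeta)$.

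Let $w=L\theta+\theta$ and $\underline w=\underline L\zeta+\zeta$. These are the values of $r\partial_r^2(r\phi)$ along outgoing and ingoing cones. Since $[\underline L,L]=(1-x)(L-\underline L)$, we have
$$\underline Lw=(1-2x)w-\theta\big((1+x)\theta^2-3x\big), \tag{2.4}$$
and the exchanged equation for $\underline w$.

We label outgoing cones by $y=-u>0$ and ingoing cones by $t\ge0$. The interior and exterior are
$$\mathcal Q^{(in)}=\{0\le t\le y,\ y>0\},\qquad \mathcal Q^{(ex)}=\{t\ge0,\ y>0\},$$
with $v=-t$ and $v=t$ respectively. They are glued along $\mathcal N=\{t=0\}$, where $r=y$. The axis is the line $t=y$ in $\mathcal Q^{(in)}$. The Cauchy horizon is the boundary $y=0$ of $\mathcal Q^{(ex)}$.

Put
$$z=t/y,\qquad \tau=\log t,\qquad \rho=\log y,\qquad \pi=\partial_\tau\log r,\qquad \omega=\partial_\rho\log r.$$
The system becomes
$$\partial_\tau(\omega,\zeta,x)=\pi\,\big((x-1)\omega,\ -x\zeta-\theta,\ (1+x)(\theta^2-x)\big), \tag{2.5}$$
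$$\partial_\rho(\pi,\theta)=\omega\,\big((x-1)\pi,\ -x\theta-\zeta\big), \tag{2.6}$$
together with the constraint $E=0$, where $E=\partial_\rho\log(1+x)-\omega(\zeta^2-x)$. Equations (2.5)–(2.6) imply
$$\partial_\tau E=-\pi(1+x)E. \tag{2.7}$$

### 2.2 Solution classes and naked singularities

We use the $C^1$ and bounded variation (BV) classes of [3]. In a $C^1$ solution, the functions $r_u,r_v,\partial_u(r\phi),\partial_v(r\phi)$ are $C^1$ up to the axis, where $r=m=0$. In a BV solution they have bounded variation along null segments. BV developments of data on an outgoing cone are unique, and $\mu\to0$ along null rays approaching a regular point of the axis [3].

As in [11, 13], a maximal development of asymptotically flat data contains a *naked singularity* if its null infinity is incomplete. This means that the ingoing null geodesics leaving the initial cone with tangent $\partial_u$ have bounded affine length as $v\to\infty$.

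Constants $c,C$, and those implicit in $\lesssim$ and $\sim$, do not depend on the profile $K$.

## 3 Main results

### 3.1 Admissible data

Fix a compact interval $J\subset(0,1)$. A profile $K\in C^1(\mathbb R;J)$ is **$\epsilon$-admissible** if $|K'|\le\epsilon$. The associated data on $\mathcal N$ are
$$r=y,\qquad \zeta=K(\rho),\qquad x=x_0(\rho). \tag{3.1}$$
Here $x_0$ is the bounded nonnegative solution of $x_0'=(1+x_0)(K^2-x_0)$. In terms of $\mu$ this equation is linear:
$$\mu'=K^2-(1+K^2)\mu.$$
Hence $x_0$ is unique, $\inf K^2\le x_0\le\sup K^2$, and $x_0=K^2+O(\epsilon)$.

For two profiles put
$$\Delta(y)=\sup_{\rho\le\log y}\big(|K-\tilde K|+|K'-\tilde K'|\big).$$
For two solutions, compared at equal $(t,y)$, put
$$\mathfrak D=|\log(r/\tilde r)|+|\mu-\tilde\mu|+|\theta-\tilde\theta|+|\zeta-\tilde\zeta|.$$

We describe an interior solution by the scale-invariant pair
$$U=(\ell,q)=\big(\log r_y,\ y\,r_y^2\,\underline w/r\big).$$
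For the $k$-self-similar interior this is a continuous function $U_k(z)$ on $[0,1]$ (Lemma A.1). Set
$$\overline U_K(t,y)=U_{K(\log y)}(t/y).$$

### 3.2 Statement of theorems

**Theorem 1 (Interior).** *Let $J\subset(0,1)$ be a compact interval. There is $\eta>0$ such that the following holds for all sufficiently small $\epsilon$. For every $\epsilon$-admissible $K$ there is a solution $\mathcal S[K]$ on $\mathcal Q^{(in)}$ with data (3.1). It has a regular center and is $C^1$ for $t>0$. Moreover:*

- *(a) (Bounds) $r\sim y-t$, $\ |\theta|+|\zeta|\lesssim r/y$, and $0\le x\le1-c$.*
- *(b) (Uniqueness) It is the only such solution for which $U$ is continuous up to $\mathcal N$ and $\sup|U-\overline U_K|\le\eta$. For constant $K=k$ it is Christodoulou's interior.*
- *(c) (Stability) Any two $\epsilon$-admissible profiles satisfy $\mathfrak D\lesssim\Delta(y)$.*
- *(d) (Continuity) If $\epsilon$-admissible profiles $K_j$ converge to $K$ in $C^1_{loc}$, then $\mathfrak D\to0$ uniformly wherever $\max(t,y)$ lies in a compact subset of $(0,\infty)$.*

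**Theorem 2 (Exterior).** *Suppose in addition that $J\subset(0,1/\sqrt3)$. For $\epsilon$ sufficiently small, $\mathcal S[K]$ extends to $\mathcal Q^{(ex)}$. The extension commutes with scaling and is $C^1$ for $t>0$. For constant $K=k$ it is $k$-self-similar. Moreover:*

- *(a) (Bounds) $r\sim\max(t,y)$, $\ |\theta|+|\zeta|\lesssim1$, and $c\le x\le1-c$.*
- *(b) (Stability) $\mathfrak D\lesssim\Delta(Cr)$ throughout $\mathcal Q^{(ex)}$, and Theorem 1(d) continues to hold.*
- *(c) (Regularity) The glued solution is BV away from $\mathcal O$. On $\{y=1\}$ the function $\partial_r(r\phi)$ is continuous, and is $C^1$ for $r\ne1$. Near $r=1$,*
$$|\partial_r^2(r\phi)|\lesssim|r-1|^{\beta-1},\qquad \beta=\frac{\inf K^2}{1-\inf K^2}.$$
- *(d) (Incomplete null infinity) The data on $\{y=1\}$ can be changed outside a large sphere so that $\phi$ is constant near infinity and the maximal development contains a naked singularity. This development agrees with $\mathcal S[K]$ near $\mathcal O$ and on $\mathcal N\cap\{y\le1\}$.*

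Let $\mathcal S^\lambda$ denote the rescaled solution, with radius $\lambda^{-1}r(\lambda t,\lambda y)$. Scaling covariance means that
$$\mathcal S[K]^\lambda=\mathcal S[K(\cdot+\log\lambda)].$$
A *blow-up limit* is a limit of $\mathcal S^{\lambda_j}$ as $\lambda_j\to0$, in the sense of Theorem 1(d).

**Corollary 3.** *Assume the hypotheses of Theorem 2.*

1. *Let $k\in J$ and $\alpha\ge0$. If $|K-k|+|K'|\le\varepsilon e^{\alpha\rho}$, then $\mathcal S[K]$ and $\mathcal S[k]$ satisfy $\mathfrak D\lesssim_\alpha\varepsilon\max(t,y)^\alpha$ everywhere.*
2. *If $K'\to0$ as $\rho\to-\infty$, the blow-up limits of $\mathcal S[K]$ are exactly the $\mathcal S[k]$ with $k$ a limit point of $K$ at $-\infty$. In particular, a single naked singularity has every $\mathcal S[k]$, $k\in J$, as a blow-up limit.*
3. *If $K$ is periodic, then $\mathcal S[K]$ is discretely self-similar.*

*Proof.* Part 1 follows from the stability estimates, and part 3 from scaling covariance.

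For part 2, every sequence of translates $K(\cdot+\log\lambda_j)$ has a subsequence converging in $C^1_{loc}$ to a constant. The continuity statements then apply. If $J=[k_0-k_1,k_0+k_1]$, the profile
$$K(\rho)=k_0+k_1\sin\big(\epsilon\log(1+\rho^2)\big)$$
is $\epsilon$-admissible and has limit set $J$. ∎

The limits in part 2 are geometrically distinct, because $\mu=k^2/(1+k^2)$ on $\mathcal N$ in $\mathcal S[k]$. The rate in part 1 is optimal, because $\zeta=K$ on $\mathcal N$.

**Remark 3.1.** The ingoing data of [13] on a $k$-self-similar background fall under part 1, with $\alpha$ large. If $K-k$ is integrable at $-\infty$, Section 5.3 gives the exponent $\beta=k^2/(1-k^2)$ of the self-similar solution.

**Remark 3.2.** Singh also treats an abstract class of backgrounds, and prescribes free exterior data on the initial cone. We treat only Christodoulou's family, and place the exterior data on a spacelike curve. We make no claim about forward stability or about smooth data.

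### 3.3 Proof outline

In [13], a large weight $|u|^{-\alpha}$ absorbs the terms contributed by the background. When $\alpha=0$ these terms must be controlled by their structure.

We write the interior problem as an integral equation whose dependence on smaller scales decays exponentially in $\log r$. By compactness, its linearization is uniformly invertible once we know that bounded linearized solutions with zero data on $\mathcal N$ vanish. To prove this, we use the mass ratio to fix the gauge. The linearized system then reduces to a wave equation without potential, which has a monotone energy for every $k^2<1$.

In the exterior we prescribe data on $\mathcal N$ and on a nearby spacelike curve, and solve towards increasing $r$. In that direction the blueshift is a damping term. Cauchy stability then carries the solution to a thin wedge at the Cauchy horizon, where the same estimate applies in reflected form.

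## 4 Interior solution: Proof of Theorem 1

### 4.1 An integral equation

Let $\mathcal X$ be the space of bounded continuous maps $\mathcal Q^{(in)}\to\mathbb R^2$, with the supremum norm $\|\cdot\|$. Given $U=(\ell,q)\in\mathcal X$, integrate from the axis at fixed $t$, with $dr=e^\ell dy'$, to define
$$r=\int_t^ye^\ell dy',\qquad \zeta=\frac1r\int_t^y\frac{rq}{y'}e^{-\ell}dy',\qquad \mu=\frac1r\int_t^y\zeta^2\exp\Big(-\int_{y'}^y\zeta^2\frac{dr}r\Big)dr. \tag{4.1}$$
For $t>0$ also define
$$G=\exp\Big(\ell(t,t)+\int_t^yx\frac{dr}r\Big),\qquad \theta=-\int_t^y\zeta\exp\Big(-\int_{y'}^yx\frac{dr}r\Big)\frac{dr}r. \tag{4.2}$$
Integrating at fixed $y$, set
$$\mathcal F^1(U)=-\int_0^t\frac{Gx}r\,dt',\qquad \mathcal F^2(U)=\int_0^t\frac{yG}{r^2}e^{2\mathcal F^1(U)}\,\zeta\big((1+x)\zeta^2-3x\big)\,dt'.$$

For a solution with a regular center, (4.1)–(4.2) hold with $G=-r_t$. Equation (2.1) and the exchanged form of (2.4) then give
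$$U=(0,K+K')+\mathcal F(U). \tag{4.3}$$
The map $\mathcal F$ commutes with scaling. Its value at $(t,y)$ depends only on the values of $U$ in $\{y'\le y\}$.

A dot denotes the first variation in a direction $A\in\mathcal X$.

**Lemma 4.1.** *On bounded subsets of $\mathcal X$ we have $r\sim y-t$, $|\zeta|\lesssim1-z$ and $0\le x\lesssim(1-z)^2$. The quantities $\log r$, $\zeta/(1-z)$ and $x/(1-z)^2$ depend smoothly on $U(t,\cdot)|_{[t,y]}$, with uniformly bounded first and second derivatives. Moreover,*
$$\frac{|\dot r|}r+\frac{|\dot\zeta|}{1-z}+\frac{|\dot x|}{(1-z)^2}\lesssim\sup_{t\le y'\le y}(y'/y)^{1/2}|A(t,y')|. \tag{4.4}$$

*Proof.* The bounds on $r$ and $\zeta$ follow from (4.1), since $r/y'\sim1-t/y'\le1-z$. The function $x$ solves $\underline Lx=(1+x)(\zeta^2-x)$ with value zero on the axis. Hence $0\le x\le\sup_{[t,y]}\zeta^2$.

Now differentiate (4.1) with respect to $U$. The outer integrals are averages over $[t,y]$. The inner integral in $\mu$ is taken against $\zeta^2dr/r\lesssim dy''/y''$, so its variations cost a factor $\log(y/y')$. With the weight in (4.4), they cost a factor $(y/y')^{1/2}$ instead. The averages of $\log^2(y/y')$ and $(y/y')^{1/2}$ over $[t,y]$ are uniformly bounded. ∎

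Fix $\gamma$ with $\max_Jk^2<\gamma<1$, and put $\delta_0=(1-\gamma)/4$. Define the open set
$$\mathcal U=\Big\{U\in\mathcal X:\ \|U\|<1+\max_{k\in J}\|U_k\|,\ \ \sup x<\gamma\Big\}.$$
For $0\le\delta\le\delta_0$ put
$$|A|_y=\sup_{t'\le y'\le y}(y'/y)^\delta|A(t',y')|.$$
We write $U_j\to U$ for uniform convergence on every set $\{y_0\le y\le y_1\}$ with $y_0>0$.

**Lemma 4.2.** *The map $\mathcal F:\mathcal U\to\mathcal X$ is twice differentiable, and the following hold uniformly in $U\in\mathcal U$ and in $\delta$.*

*(i) We have $|\mathcal F(U)|\lesssim z^{4\delta_0}$, and*
$$|D\mathcal F(U)A|\lesssim\int_0^t\Big(\frac y{t'}\Big)^{\gamma+\delta_0}\sup_{[t',y]}|A(t',\cdot)|\,\frac{dt'}y\lesssim z^{2\delta_0}|A|_y,$$
$$|D^2\mathcal F(U)[A,A']|\lesssim|A|_y\|A'\|.$$

*(ii) The functions $\mathcal F(U)$ and $D\mathcal F(U)A$, with $|A|_{y_1}\le1$, are equicontinuous on $\{y_0\le y\le y_1\}$.*

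*(iii) If $U_j\to U$ in $\mathcal U$, then $\mathcal F(U_j)\to\mathcal F(U)$. If also $|A_j|_{1}\le1$, then $(D\mathcal F(U_j)-D\mathcal F(U))A_j\to0$ on $\{y\le1\}$.*

*Proof.* In the integral defining $G$, use $x\lesssim(1-z)^2$ for $y'\le2t$ and $x<\gamma$ beyond. This gives $G\lesssim(y/t)^\gamma$. The variations of $\log G$ cost a factor $1+\log(y/t)$.

By Lemma 4.1, both integrands in $\mathcal F$ equal $(1-z)G/y$ times factors with bounded derivatives. For $\mathcal F^2$ we also use the bounds just obtained for $\mathcal F^1$. This proves (i).

For (ii) and (iii), the bounds in (i) show that the part $t'\le\varepsilon$ of each integral is uniformly small. The part $t'\ge\varepsilon$ involves only the values of $U$ and $A$ in $\{y'\ge\varepsilon\}$, and is Lipschitz in $U$. This proves (iii).

Equicontinuity in $t$ follows from the integrable bounds on the integrands. For equicontinuity in $y$, discard also the small part $t'\ge y-\varepsilon$. On the remaining part, $r,\zeta,x,G$ and their variations are uniformly Lipschitz in $y$, by (4.1)–(4.2). This gives (ii), first for $\mathcal F^1$ and then for $\mathcal F^2$. ∎

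**Lemma 4.3.** *A solution $U\in\mathcal U$ of (4.3) defines a solution of (2.1)–(2.3) with data (3.1) and a regular center. It is $C^1$ for $t>0$, and $|w|\lesssim1$ on $\{z=1/2\}$. Likewise, if $A=D\mathcal F(U_k)A$, the associated variations solve the linearization of (2.1)–(2.3).*

*Proof.* The two $\underline L$ equations hold by (4.1)–(4.2). We recover the others in three steps.

First, $r_t+G$ vanishes on the axis, and its $y$-derivative vanishes by the equation for $\ell$. This gives $r_t=-G$ and (2.1).

Second, the functions $\partial_t(r\zeta)$ and $r_t(\zeta-x\zeta-\theta)$ vanish on the axis. Both have $y$-derivative
$$\frac{r_tr_y}r\Big[(1-x)\underline w-\zeta\big((1+x)\zeta^2-3x\big)\Big].$$
For the first function this follows from the equation for $q$. For the second it follows from the $\underline L$ equations. Hence $L\zeta=-x\zeta-\theta$.

Third, the defect
$$E'=\partial_t\log(1+x)-\frac{r_t}r(\theta^2-x)$$
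satisfies $\underline LE'=-(1+x)E'$, by the exchanged form of (2.7). It is bounded at the axis, so it vanishes.

Each step solves a linear equation in $y$ for a defect. If (4.3) holds to first order in a parameter, the same steps show that (2.1)–(2.3) hold to first order. This proves the linearized statement. The data (3.1) follow from (4.1) at $t=0$.

It remains to check regularity. The functions $\zeta/r$, $\theta/r$ and $x/r^2$ are continuous up to the axis. By (2.3), $x/r$ is therefore $C^1$ there. Differentiating $\mathcal F^1$ and $G$ gives $r_y,r_t\in C^1$.

Next, $\underline L(\phi+\zeta)=\underline w$ and $L(\phi+\zeta)=-x\zeta$, so $\phi+\zeta\in C^1$. Finally, $\phi+\theta$ equals $\phi$ on the axis and solves $\underline L(\phi+\theta)=-x\theta$. This is a linear equation in $y$ with coefficients that are $C^1$ in $t$, so $\phi+\theta\in C^1$. All these bounds are scale invariant for $z\ge1/2$, which gives the bound on $w$. ∎

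**Lemma 4.4.** *Let $x_k(z)$ denote the value of $x$ for $U_k$. As $\epsilon\to0$, uniformly over $\epsilon$-admissible $K$,*
$$\sup\big|x[\overline U_K]-x_{K(\log y)}(z)\big|\to0,\qquad \big\|(0,K+K')+\mathcal F(\overline U_K)-\overline U_K\big\|\to0.$$

*Proof.* Suppose one of the limits fails along a sequence $K_j$ with $\epsilon_j\to0$. Rescale the offending points to $y=1$, and pass to a subsequence with $K_j(0)\to k$. Then $\overline U_{K_j}\to U_k$.

The first claim now follows from (4.4). Since $x_k\le k^2$, it implies $\overline U_K\in\mathcal U$ for small $\epsilon$. The second claim then follows from Lemma 4.2(iii), because $U_k$ solves (4.3) with $K=k$. ∎

Consequently, for small $\eta$ and $\epsilon$, the closed $\eta$-ball about $\overline U_K$ lies in $\mathcal U$. On this ball we also have $x\ge c$ for $z\le1/2$.

### 4.2 A Liouville theorem

**Proposition 4.5.** *Let $0<k<1$. If $A$ is bounded and continuous on $\{y\le1\}$ and $A=D\mathcal F(U_k)A$, then $A=0$.*

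*Proof.* Undotted quantities refer to the self-similar solution. We use the notation of Lemma A.1.

*Step 1: gauge-invariant variables.* The function $x$ is strictly monotone along the self-similar orbit. We may therefore write $\zeta=\mathsf Z(x)$ and $\theta=\mathsf T(x)$. Define
$$Z=r_y\big(\dot\zeta-\mathsf Z'\dot x\big),\qquad T=r_t\big(\dot\theta-\mathsf T'\dot x\big),\qquad W=-r\,\frac{\zeta+\theta}{\zeta-\theta}.$$
By Lemma A.1, $W>0$ away from the axis.

Every solution of (2.2)–(2.3) satisfies
$$L\big(\zeta-\mathsf Z(x)\big)=-x\zeta-\theta-\mathsf Z'(x)(1+x)(\theta^2-x).$$
Both $\zeta-\mathsf Z(x)$ and the right side vanish along the orbit. So the variation of $L$ does not contribute, and linearization gives
$$(L+x)\big(\dot\zeta-\mathsf Z'\dot x\big)=-\big(1+2(1+x)\theta\,\mathsf Z'\big)\big(\dot\theta-\mathsf T'\dot x\big).$$
Subtracting the two equations in (2.3) gives $(1+x)\mathsf Z'=(\underline L\zeta-L\zeta)/(\zeta^2-\theta^2)$. By (2.2),
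$$1+2(1+x)\theta\,\mathsf Z'=1+\frac{2\theta(\underline L\zeta+x\zeta+\theta)}{\zeta^2-\theta^2}=-\underline L\log W.$$
The exchange only changes the sign of $W$. Using (2.1), we conclude that
$$\partial_tZ=(\partial_y\log W)\,T,\qquad \partial_yT=(\partial_t\log W)\,Z. \tag{4.5}$$

*Step 2: boundary behavior.* Near the axis, $\dot\zeta,\dot\theta=O(1-z)$ and $\dot x=O((1-z)^2)$. Also $\mathsf Z',\mathsf T'=O((1-z)^{-1})$ and $W\sim y(1-z)^2$. Hence
$$|Z|+|T|\lesssim1-z\qquad\text{for }z\ge1/2.$$

Now let $z\le1/2$. Lemma 4.2(i) gives $|A|\lesssim z^p$ with $p=2\delta_0$. By (4.4), $\dot r/r$, $\dot\zeta$ and $\dot x$ obey the same bound. The ratio $\mathsf Z'=\zeta_s/x_s$ is bounded here, so $|Z|\lesssim z^p$.

The orbit converges exponentially to its endpoint. Hence, for some $\nu>0$,
$$W\sim y,\qquad |\partial_y\log W|\lesssim y^{-1},\qquad |\partial_t\log W|\lesssim y^{-1}z^{\nu-1}.$$
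Decrease $\nu$ if necessary so that $(1-p)/\nu$ is not an integer. Integrate the second equation of (4.5) from $y=2t$, and then the first from $t=0$. This gives
$$|T|\lesssim1+z^{p+\nu-1},\qquad |Z|\lesssim z+z^{p+\nu}.$$
After finitely many repetitions, $|T|\lesssim1$ and $|Z|\lesssim z$.

*Step 3: a monotone energy.* The function $W$ is homogeneous of degree one in $(t,y)$. Hence (4.5) implies
$$\partial_t\Big(\frac{Z^2}t\Big)+\partial_y\Big(\frac{T^2}y\Big)=-P^2,\qquad P=\frac Zt-\frac Ty. \tag{4.6}$$
By Step 2, there is no flux through $\mathcal N$ or through the axis. Thus the bounded function
$$\mathcal E(y)=\frac1y\int_0^yT^2\,dt$$
is nonincreasing, and $\iint_{y\le1}P^2\,dt\,dy<\infty$.

*Step 4: an integrated estimate.* Put $\chi=-\int_0^tT/W\,dt'$. By (4.5),
$$\chi_t=-T/W,\qquad \chi_y=Z/W,\qquad \partial_t(WZ)=\partial_y(WT).$$
The middle identity uses $Z\to0$ at $\mathcal N$. Thus $\chi$ solves the wave equation $\partial_t(W^2\chi_y)+\partial_y(W^2\chi_t)=0$.

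Let $\psi=W\chi$. Then $|\psi|\lesssim t$. Also $\psi\to0$ at the axis, where $\chi$ grows at most logarithmically.

Multiply the wave equation by $\chi/(ty)$ and use $P=W(t\chi_t+y\chi_y)/(ty)$. The result is
$$-\frac{2ZT}{ty}=\partial_t\Big(\frac{\psi Z}{ty}+\frac{\psi^2}{2ty^2}\Big)+\partial_y\Big(\frac{\psi^2}{2t^2y}-\frac{\psi T}{ty}\Big).$$
The fluxes through $\mathcal N$ and the axis vanish. The flux through any cone $\{y=\text{const}\}$ is uniformly bounded. Since
$$\frac{Z^2}{t^2}+\frac{T^2}{y^2}=P^2+\frac{2ZT}{ty},$$
Step 3 gives $\int_0^1\mathcal E\,dy/y<\infty$. As $\mathcal E$ is nonnegative and nonincreasing, it vanishes identically. Hence $T=0$. By (4.5) and $Z|_{\mathcal N}=0$, also $Z=0$.

*Step 5: the gauge.* Put $\vartheta=\dot x/x_s$. The equalities $Z=T=0$ say that
$$(\dot\zeta,\dot\theta,\dot x)=\vartheta\,\partial_s(\zeta,\theta,x).$$
Along the orbit, (2.3) reads $\partial_t\log r=a\,\partial_ts$ and $\partial_y\log r=\underline a\,\partial_ys$, with $s=s(x)$. The linearization of (2.3) is therefore
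$$\partial_t\big(\dot r/r-a\vartheta\big)=0,\qquad \partial_y\big(\dot r/r-\underline a\vartheta\big)=0.$$
As $t\to0$, both $\dot r/r$ and $a\vartheta=\dot x/((1+x)\underline an)$ tend to zero. Thus $\dot r/r=a\vartheta$.

It follows that $(\underline a-a)\vartheta=(\zeta-\theta)\vartheta$ is independent of $y$. It vanishes at the axis, where $\vartheta$ is bounded. Hence $\vartheta=0$, so $\dot r=\dot\zeta=0$, and finally $A=0$. ∎

### 4.3 The linear estimate

**Proposition 4.6.** *There are $\delta\in(0,\delta_0]$ and $C$ such that the following holds for $\epsilon$ small. Let $K$ be $\epsilon$-admissible, and let $\mathcal A=D\mathcal F(\overline U_K)$. Every $A$ that is bounded and continuous on $\{y'\le y\}$ satisfies*
$$|A|_y\le C\,|(1-\mathcal A)A|_y. \tag{4.7}$$
*Moreover, $1-\mathcal A$ is invertible on $\mathcal X$, with $\|(1-\mathcal A)^{-1}\|\le C$.*

*Proof.* Suppose (4.7) fails along sequences with $\epsilon_j,\delta_j\to0$ and constants $C_j\to\infty$. Choose points where the weighted supremum is almost attained, rescale them to $y=1$, and normalize. We obtain functions $A_j$ on $\{y\le1\}$ with
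$$|A_j|\le y^{-\delta_j},\qquad \max_t|A_j(t,1)|\ge\tfrac12,\qquad |(1-\mathcal A_j)A_j|\le o(1)\,y^{-\delta_j}.$$

Along a subsequence, $\overline U_{K_j}\to U_k$ for some $k\in J$. By Lemma 4.2(ii), a further subsequence has $A_j\to A$, with $|A|\le1$ and $A\ne0$. Lemma 4.2(i),(iii) and dominated convergence give $A=D\mathcal F(U_k)A$. This contradicts Proposition 4.5.

For surjectivity, first let $f\in\mathcal X$ vanish for $y\le y_0$. Then every $\mathcal A^nf$ vanishes there too. On $\{y\le y_1\}$, Lemma 4.2(i) gives
$$|\mathcal A^nf|\le\|f\|\,(C't^{3\delta_0})^n/n!,$$
where $C'$ depends on $y_0$ and $y_1$. The Neumann series therefore converges to a solution of $(1-\mathcal A)A=f$. By (4.7), $\|A\|\le C\|f\|$.

For general $f$, cut off at $y_0$ and let $y_0\to0$. Since $\delta>0$, the cutoffs converge to $f$ in every norm $|\cdot|_y$. By (4.7), the solutions converge as well. ∎

### 4.4 Concluding the proof of Theorem 1

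Write $U=\overline U_K+A$. Equation (4.3) becomes
$$A=(1-\mathcal A)^{-1}\Big[\mathrm{Res}+\mathcal F(\overline U_K+A)-\mathcal F(\overline U_K)-\mathcal AA\Big],$$
where $\mathrm{Res}$ is the residual in Lemma 4.4. Choose $\eta$ small, and then $\epsilon$ small. By Lemma 4.2(i) and Proposition 4.6, the right side is a contraction of the ball $\|A\|\le\eta$. Its fixed point satisfies $\|A\|\lesssim\|\mathrm{Res}\|$. With Lemma 4.3, this proves existence and (b).

Since $x\ge c$ for $z\le1/2$, the exponential kernel in the formula (4.2) for $\theta$ is $O((y'/y)^c)$. Together with Lemma 4.1, this proves (a). It also shows that $\theta$ extends continuously to $\mathcal N$, and that $\theta$ depends on $U$ in a Lipschitz manner.

For (c), there is nothing to prove if $\Delta(y)\ge\epsilon$, since $\mathfrak D$ is bounded. Otherwise, for $\epsilon$ small, both solutions lie within $\eta$ of $\overline U_K$ on $\{y'\le y\}$. Subtracting their equations gives
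$$|(1-\mathcal A)(U-\tilde U)|_y\le\Delta(y)+C\eta\,|U-\tilde U|_y.$$
For small $\eta$, (4.7) yields $|U-\tilde U|_y\lesssim\Delta(y)$. Since $\Delta$ is nondecreasing, $|U-\tilde U|\lesssim\Delta(y)$ on all of $\{y'\le y\}$. Lemma 4.1 and (4.2) now give (c).

For (d), the solutions $U_j$ are equicontinuous by (4.3) and Lemma 4.2(ii). Every limit point solves (4.3) for $K$ and lies within $\eta$ of $\overline U_K$. By uniqueness, $U_j\to U$. The convergence of $\mathfrak D$ follows from (4.4) and the kernel bound for $\theta$. Uniqueness also gives scaling covariance. ∎

## 5 Exterior solution: Proof of Theorem 2

Let $J\subset(0,1/\sqrt3)$ and $k_-=\min J$. Write
$$X=\tau-\rho,\qquad V=(\omega,\zeta,x),\qquad Y=(\pi,\theta).$$
Let $(V_k,Y_k)(X)$ be the self-similar exterior of Lemma A.2. For a large $M$, chosen below, define
$$\mathcal R_{\rm I}=\{X\le-M\},\qquad \mathcal R_{\rm II}=\{|X|\le M\},\qquad \mathcal R_{\rm III}=\{X\ge M\}.$$
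These regions are separated by $\Sigma=\{X=-M\}$ and $\Sigma'=\{X=M\}$.

### 5.1 A thin wedge

Define the boxes
$$\mathcal B'=[\tfrac78,\tfrac98]\times[-1,1]\times[\tfrac34k_-^2,\tfrac25],\qquad \mathcal B=[\tfrac34,\tfrac54]\times[-2,2]\times[\tfrac12k_-^2,\tfrac12].$$
In $\mathcal R_{\rm I}$ put $h=\rho-\tau-M\ge0$. Let $\delta_1=k_-^2/4$, and write
$$\|f\|_\rho=\sup_{\rho'\le\rho}e^{-\delta_1(\rho-\rho')}|f|.$$

**Lemma 5.1.** *There is $\sigma\in(0,1/10]$, depending only on $k_-$, with the following property. Prescribe $C^1$ data $V_0(\rho)\in\mathcal B'$, either on $\mathcal N$ or on $\Sigma$. Prescribe $C^1$ data $Y_0(\rho)=(\pi_0,\theta_0)$ on $\Sigma$, with $0<\pi_0\le\sigma$ and $|\theta_0|\le2/k_-$.*

*Then (2.5)–(2.6) has a unique solution in $\mathcal R_{\rm I}$ with $V\in\mathcal B$. It is $C^1$, and*
$$0<\pi\le\sigma e^{-3h/8},\qquad |\theta|\le4/k_-^2. \tag{5.1}$$
*Two such solutions satisfy*
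$$|V-\tilde V|+e^{h/4}|\pi-\tilde\pi|+|\theta-\tilde\theta|\lesssim\|V_0-\tilde V_0\|_\rho+\|Y_0-\tilde Y_0\|_\rho. \tag{5.2}$$

*Proof.* Given a continuous $V$ with values in $\mathcal B$, solve the linear equations (2.6) from $\Sigma$. We have $(1-x)\omega\ge3/8$, $x\ge k_-^2/2$ and $|\zeta|\le2$. This gives (5.1).

Insert $V$ and $Y$ into the right side of (2.5), and integrate in $\tau$ from the data $V_0$. By (5.1), the result differs from $V_0$ by $O(\sigma)$. For small $\sigma$ it lies in $\mathcal B$.

The damping rates in (2.6) are at least $3/8$ for $\pi$, and at least $3k_-^2/8>\delta_1$ for $\theta$. For two inputs and two sets of data, it follows that
$$|\theta-\tilde\theta|\lesssim\|Y_0-\tilde Y_0\|_\rho+\|V-\tilde V\|_\rho,$$
$$|\pi-\tilde\pi|\lesssim e^{-h/4}\big(\|Y_0-\tilde Y_0\|_\rho+\sigma\|V-\tilde V\|_\rho\big).$$
The outputs therefore differ by at most
$$C\big(\|V_0-\tilde V_0\|_\rho+\|Y_0-\tilde Y_0\|_\rho+\sigma\|V-\tilde V\|_\rho\big).$$
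For small $\sigma$ the map is a contraction in the supremum norm, and (5.2) follows.

By (2.6), $|\partial_\rho\pi|\lesssim\pi$ and $|\partial_\rho\theta|\lesssim1$. Thus (2.5) is an ordinary differential equation with integrable coefficients and $C^1$ dependence on the parameter $\rho$. Hence $\partial_\rho V$ is continuous up to $\mathcal N$. In the same way, (2.6) shows that $\partial_\tau Y$ is continuous for $t>0$. ∎

By Lemma A.2, we can fix $M$ so that, for all $k\in J$ and $X\le-M$, we have $\pi_k\le\sigma/2$ and $|\theta_k|\le3/(2k_-)$, and $V_k$ lies in a fixed compact subset of the interior of $\mathcal B'$.

### 5.2 Regions I–III

*Region I.* Apply Lemma 5.1 with
$$V_0=(1,K,x_0)\ \text{ on }\mathcal N,\qquad Y_0(\rho)=Y_{K(\rho)}(-M)\ \text{ on }\Sigma.$$
The constraint holds on $\mathcal N$, so it holds throughout by (2.7).

Fix $\rho$ and put $k=K(\rho)$. At any $\rho'$, the data differ from those of $(V_k,Y_k)$ by $O(\epsilon(1+|\rho-\rho'|))$. By (5.2), the solution at $\rho$ is within $O(\epsilon)$ of $(V_k,Y_k)$.

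*Region II.* Solve the semilinear system (2.5)–(2.6) with the Cauchy data induced on $\Sigma$. A point $(\tau,\rho)\in\mathcal R_{\rm II}$ depends only on the part of $\Sigma$ with $\rho'\in[\rho,\rho+2M]$. There the data are within $O(\epsilon)$ of $(V_k,Y_k)$, for $k=K(\rho)$.

These reference solutions are uniformly bounded on $|X|\le M$. For small $\epsilon$, Grönwall's inequality gives a $C^1$ solution on $\mathcal R_{\rm II}$ within $O(\epsilon)$ of $(V_k,Y_k)$. It also gives Lipschitz dependence on the data in the supremum norm. The solutions match in $C^1$ across the noncharacteristic curve $\Sigma$, and (2.7) propagates the constraint.

*Region III.* The exchange $(\tau,\pi,\theta)\leftrightarrow(\rho,\omega,\zeta)$ maps $\mathcal R_{\rm III}$ to $\mathcal R_{\rm I}$ and preserves the reference solutions. For small $\epsilon$, the data induced on $\Sigma'$ therefore satisfy the exchanged hypotheses of Lemma 5.1, with both $V_0$ and $Y_0$ given on $\Sigma'$.

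The lemma yields a solution on all of $\mathcal R_{\rm III}$, with
$$0<\omega\le\sigma e^{-3(X-M)/8}. \tag{5.3}$$
Both equations for $x$ hold on $\Sigma'$, because the tangential derivative of $x$ agrees with that from Region II. The exchanged form of (2.7) propagates them.

Define $\log r=\rho+\int_{-\infty}^\tau\pi\,d\tau'$. Since $\partial_\rho\pi=\partial_\tau\omega$, we have $\partial_\rho\log r=\omega$. Then $r\sim y$ in Regions I and II, and $r\sim t$ in Region III by (5.3). This proves (a).

For (b), the data in Region I depend on $K$ in a Lipschitz manner. Combine (5.2), the Lipschitz dependence in Region II, and the exchanged form of (5.2). At $(\tau,\rho)$, the resulting bound involves the profiles only at arguments
$$\rho'\le\max(\rho,\tau+M)\le\log r+C.$$
The factor $e^{h/4}$ in (5.2) controls the integrals defining $\log(r/\tilde r)$. Thus $\mathfrak D\lesssim\Delta(Cr)$. The exponential weights in (5.2) give the continuity statement. The construction commutes with scaling, and reproduces $(V_k,Y_k)$ when $K=k$.

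### 5.3 Regularity across the past light cone

The following argument applies on both sides of $\mathcal N$. Work in $\{z\le z_0\}$, where $z_0=1/2$ in the interior and $z_0=e^{-M}$ in the exterior.

There $\theta$ is bounded and $|\pi|\lesssim z^c$. Integrating (2.5) from $\mathcal N$ gives
$$|\omega-1|+|\zeta-K|+|x-x_0|\lesssim z^c.$$
On $\{z=z_0\}$ we have $|\pi|\sim1$ and $|w|\lesssim1$. In the interior the bound on $w$ is part of Lemma 4.3. In the exterior it follows from (2.6) and the $C^1$ bound on $Y_0$.

Since $x_0\le1/3$, integrating (2.6) and (2.4) from $\{z=z_0\}$ gives
$$|\pi|\sim\exp\Big(-\int_\tau^\rho(1-x_0)\Big),\qquad |w|\lesssim\exp\Big(\int_\tau^\rho(1-2x_0)\Big).$$
It follows that
$$|r-y|/y\sim\int_{-\infty}^\tau|\pi|\,d\tau'\sim|\pi|.$$
The inequality $x_0\ge\inf K^2$ is equivalent to $1-2x_0\le(1-\beta)(1-x_0)$. Therefore
$$|w|\lesssim\big(|r-y|/y\big)^{\beta-1}. \tag{5.4}$$
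If $K-k$ is integrable at $-\infty$, then so is $x_0-k^2$. In that case (5.4) holds for $y\le1$ with $\beta=k^2/(1-k^2)$, with a constant depending on the integral.

By (5.4), $\theta$ has a limit at $\mathcal N$ from each side. Both limits are bounded solutions of
$$\theta'=-x_0\theta-K.$$
Since $x_0\ge k_-^2$, this equation has exactly one bounded solution, and that solution satisfies $\theta\le-c$. So $\theta$ is continuous across $\mathcal N$.

Near $\mathcal N$, use $v=r(t,1)-1$ as the label of the ingoing cones. By (2.1),
$$r_v=\exp\int_1^y x\,\frac{r_y}r\,dy'.$$
This function is positive and locally Lipschitz across $\mathcal N$. By (5.4), $\partial_v(r\phi)=r_v(\phi+\theta)$ is absolutely continuous in $v$. Hence the equations hold across $\mathcal N$ and the glued solution is BV. This proves (c).

### 5.4 Asymptotically flat truncation

Let $t_0=e^M$, so that $(t_0,1)\in\Sigma'$, and put $r_0=r(t_0,1)$. By (5.3) and $\sigma\le1/10$,
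$$r(t_0,y)\ge\tfrac34r_0\qquad\text{for }0<y\le1.$$
Also $2m(t_0,1)\le r_0/3$, since $x\le1/2$.

Keep the solution unchanged for $t\le t_0$. On $\{y=1\}$, continue $\theta$ beyond $r_0$ as a $C^1$ function that vanishes for large $r$ and satisfies $\int_{r_0}^\infty\theta^2dr\le r_0/6$. Since $\partial_r(2m)=(1-\mu)\theta^2$, we have $2m\le r_0/2$ on this cone. The new data are asymptotically flat.

Solve the characteristic problem in $\{v\ge r_0-1,\ 0<y\le1\}$, with $v=r-1$ on $\{y=1\}$. As long as the solution exists, both $r$ and $m$ increase with $y$ and with $v$. Hence
$$r\ge\tfrac34r_0,\qquad 0\le2m\le\tfrac12r_0,\qquad \mu\le\tfrac23.$$
In particular, $\int x\,dr/r\le2$ along every null segment in this region. By (2.1),
$$r_v\sim1,\qquad r_y\sim r_y(t_0,y). \tag{5.5}$$
Equations (2.2) now form a linear system whose coefficients are bounded on compact rectangles. All unknowns in (2.5)–(2.6) thus remain bounded on such rectangles, and the solution extends to the whole region.

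The ingoing null geodesic leaving the initial cone at $v$, with tangent $\partial_u$, has affine length
$$\int_0^1\frac{\Omega^2(y,v)}{\Omega^2(1,v)}\,dy.$$
Since $\Omega^2=4(1+x)r_yr_v$, (5.5) bounds this by $Cr_0/r_y(t_0,1)$, uniformly in $v$.

Finally, the axis reaches $\mathcal O$ in finite proper time, because $\Omega\sim1$ there in the coordinates $(t,y)$. Along $\mathcal N$ we have $\mu\ge c$, and the scalar curvature satisfies
$$2(1-\mu)\theta\zeta/r^2\le-c\,r^{-2}.$$
Thus no BV extension contains $\mathcal O$. The region $\{0<y\le1\}$ is therefore the maximal development, and its null infinity is incomplete. This proves (d). ∎

## Appendix A. The $k$-self-similar solutions

The solutions below are due to Christodoulou [4]. We give short derivations, because we need specific sign conditions and continuous dependence on $k$.

### A.1 The interior solution

Put
$$a=k-\zeta,\qquad \underline a=k-\theta,\qquad x=k^2-a\underline a,\qquad n=-(\theta+\zeta),$$
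and consider the planar system
$$\zeta_s=-a(x\zeta+\theta),\qquad \theta_s=-\underline a(x\theta+\zeta). \tag{A.1}$$

**Lemma A.1.** *Let $0<k<1$. System (A.1) has an orbit from $(\zeta,\theta)=(0,0)$ to $(k,-1/k)$ along which*
$$0<\zeta<k,\qquad n>0,\qquad x_s=(1+x)a\underline an>0.$$
*As $s\to-\infty$, we have $\zeta\sim-\theta\sim e^{ks}$ and $n\sim x\sim e^{2ks}$. As $s\to\infty$, the orbit converges exponentially. The formulas*
$$\log\frac yt=\int_{-\infty}^s(\zeta-\theta)\,ds',\qquad \log\frac ry=-\int_s^\infty a\,ds' \tag{A.2}$$
*define a self-similar interior with a regular center and with $Ls=1/a$, $\underline Ls=1/\underline a$. The function $U_k(z)$ is continuous on $(0,1)\times[0,1]$ and solves (4.3) with $K=k$.*

*Proof.* Direct differentiation gives the formula for $x_s$, and
$$n_s=-2\theta\zeta(1-x)-n(k+kx+xn). \tag{A.3}$$
The origin is a saddle with eigenvalues $\pm k$. Take the unstable branch tangent to $\theta=-\zeta<0$. Along it, (A.3) and $x=-kn-\theta\zeta$ give
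$$n=\frac{2\zeta^2}{3k}(1+o(1)),\qquad x=\frac{\zeta^2}3(1+o(1)).$$

As long as $0<\zeta<k$ and $n>0$, the function $x$ increases and lies in $(0,k^2)$. Moreover $\zeta_s=a(n+(1-x)\zeta)>0$. The line $\zeta=k$ is invariant, and (A.3) prevents $n$ from vanishing. So these inequalities persist.

Since $x$ increases, the equation for $\theta$ keeps $\theta$ bounded. The orbit is therefore global. The equation for $\zeta$ forces $a\to0$. Hence $x\to k^2$ and $\theta\to-1/k$. The endpoint is a sink, with eigenvalues $-(1/k-k^3)$ and $-k(1+k^2)$.

From (A.2),
$$\omega=\frac{\underline a}{\zeta-\theta},\qquad \pi=-\frac a{\zeta-\theta}.$$
This gives $Ls=1/a$ and $\underline Ls=1/\underline a$, and hence (2.2). Equations (2.3) follow from
$$\theta^2-x=\underline an,\qquad \zeta^2-x=an.$$
Finally, $\omega_s=(x-1)a\underline a/(\zeta-\theta)$, which is (2.1).

We have $r_y=\omega r/y$ and $\underline w=\zeta+\zeta_s/\underline a$. As $s\to-\infty$, each of $1-z$, $r/y$, $\zeta-\theta$ and $\underline w$ is asymptotic to a positive multiple of $e^{ks}$. So $U_k$ has a limit at the axis. As $s\to\infty$, $U_k\to(0,k)$.

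Both limits are locally uniform in $k$, by continuous dependence of the unstable manifold and hyperbolicity of the sink. This proves continuity. Integrating the equations for $U_k$ from $t=0$ gives (4.3). ∎

### A.2 The exterior solution

We use the time-symmetric member of Christodoulou's family of continuations.

**Lemma A.2.** *Let $0<k^2<1/3$. There is a solution of (2.5)–(2.6) and the constraint that depends only on $X\in\mathbb R$. It is smooth in $(k,X)$, is invariant under the exchange, and has $\omega,\pi>0$. Locally uniformly in $k$,*
$$k^2\le x\le1-c,\qquad (\omega,\zeta,x,\pi,\theta)\to(1,k,k^2,0,-1/k)\quad\text{as }X\to-\infty.$$

*Proof.* Set
$$\omega=1-\pi,\qquad \theta=k+\omega b,\qquad \zeta=k-\pi b,\qquad x=k^2+\pi\omega b^2.$$
Substitution shows that (2.5)–(2.6) and the constraint hold whenever
$$\pi'=(1-x)\pi\omega,\qquad b'=k(1+x)+x(1-2\pi)b.$$
Take $\pi(0)=1/2$ and $b(0)=0$. The solution is invariant under $(X,\pi,b)\mapsto(-X,1-\pi,-b)$, which is the exchange. It therefore suffices to consider $X>0$.

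Put
$$\Lambda=\frac{2k}{1-k^2},\qquad B=2\pi-1-\Lambda\pi\omega b.$$
Then $B(0)=0$, and
$$B'=\Lambda\pi\omega b\,B+\frac{2(1-3k^2)}{(1-k^2)^2}\,\pi\omega(1-x), \tag{A.4}$$
$$x'=\pi\omega b(1+x)\big(\Lambda(1-x)-bB\big). \tag{A.5}$$

As long as $x<1$, we have $1/2<\pi<1$ and $0<b\le2kX$. Since $k^2<1/3$, (A.4) also gives $0<B<1$. Then (A.5) gives
$$x'\le2\Lambda\pi\omega b\,(1-x).$$
Thus $x<1$ persists, and the solution is global.

By (A.4), $(\log B)'\ge\Lambda\pi\omega b$. Since $B<1$, it follows that $\int_0^\infty\pi\omega b\,dX<\infty$. The inequality for $x'$ now gives $1-x\ge c$.

Consequently $\omega\to0$ exponentially, $x\to k^2$, and $b\to k+1/k$. The endpoint is a sink with eigenvalues $-(1-k^2)$ and $-k^2$. Hence the bounds and the convergence are locally uniform in $k$. The exchange gives the stated limit at $X=-\infty$. ∎
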